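# Functional Estimation for Dense High-Dimensional Nonlinear Models under Arbitrary Sub-Gaussian Designs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study estimation of one coefficient in a generalized linear model with $p\ge 2n$ covariates, when the coefficient vector is dense and the law of the covariates is unknown. The design may be any sub-Gaussian vector whose second-moment matrix has spectrum in $[\kappa^{-1},1]$. For linear, logistic, probit and Poisson regression, we prove that the minimax mean squared error is
$$\exp\Big\{-\Theta\Big(\frac{\log n}{\sqrt\kappa\,\log(p/n)}\Big)\Big\},$$
uniformly in $p$ and in all $n,\kappa$ above absolute constants. The rate is therefore polynomial at every fixed ratio $p/n$, and consistency is possible exactly when $\sqrt\kappa\log(p/n)=o(\log n)$. The upper bound extends to convex M-estimation with an analytic score. It gives polynomial rates for the average treatment effect under a logistic propensity score, with no outcome model. We attain it by analytically continuing the population ridge path from infinite penalty to zero penalty. For least squares we also determine the exact exponent over all sub-Gaussian designs, without assuming a linear model.

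## 1. Introduction

An adjusted odds ratio and an average treatment effect are single numbers, but they are defined through regressions that may involve more covariates than observations. The covariates in such studies are often discrete and strongly dependent, and their effects need not be sparse. We consider $n$ independent observations from a generalized linear model (GLM) with coefficient vector $\beta\in\mathbb R^p$. The target is $v^\top\beta$ for a known unit vector $v$. We assume only that $\beta$ has bounded norm and that the design is sub-Gaussian with eigenvalues in $[\kappa^{-1},1]$.

When $p>n$, no consistent estimate of $\beta$ is available as a starting point. Existing theory replaces it with detailed knowledge of the design, which supplies either a Gaussian integration by parts or a Marchenko–Pastur equation. Neither identity holds for a general sub-Gaussian vector. The question of this paper is whether a coefficient of a nonlinear model can be estimated without them, and how accurately. Maleki et al. (2026) list both optimal functional estimation and non-Gaussian designs among the main open directions in proportional asymptotics.

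For Gaussian designs, Sur and Candès (2019) describe the logistic maximum likelihood estimator, and Bellec (2025) gives adjustments for regularized estimators. Celentano and Wainwright (2023) estimate a missing-data mean with $p>n$ when the Gaussian covariance is known. Chen, Liu and Mukherjee (2024) obtain $\sqrt n$-consistent moment estimators for GLMs and treatment effects with known covariance. Their extension beyond Gaussianity requires independent latent coordinates and further conditions on $\beta$. Their GLM results for unknown covariance again use Gaussian designs.

When the covariance is unknown, Kong and Valiant (2018) estimate explained variance with $n=o(p)$ by polynomial approximation. They also treat logistic models with Gaussian covariates. Verzelen and Gassiat (2018) show that signal strength cannot be estimated when $p\ge n^{1+c}$. The work closest to ours is Lu (2026). For the linear model with a design that is a linear image of independent entries, and for fixed $\kappa$ and bounded $\gamma=p/n>1$, Lu proves that the minimax risk is of order $n^{-\alpha(\kappa,\gamma)}$. Here $\alpha$ is a ratio of elliptic integrals, and $\alpha\sim4/(\sqrt\kappa\log(16\gamma))$ for large $\kappa$ and $\gamma$. That estimator relies on the linearity of the model and on a local law for sample covariance matrices.

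A separate literature removes bias by higher-order expansions and allows general distributions (Robins et al., 2008; Koltchinskii, 2022; Chang and Kuchibhotla, 2026). These methods expand around a consistent preliminary estimator. For dense $p$-dimensional parameters they require $p=o(n)$.

This paper treats nonlinear models, arbitrary sub-Gaussian designs and $p>n$ together. For linear, logistic, probit and Poisson regression, we prove
$$c\,e^{-C\Lambda}\le\inf_{\widetilde\tau}\sup_P\mathbb E_P(\widetilde\tau-v^\top\beta)^2\le C\,e^{-c\Lambda},\qquad \Lambda=\frac{\log n}{\sqrt\kappa\,\log(p/n)}.\tag{1}$$
The constants do not depend on $n$, $p$ or $\kappa$. Thus nonlinearity and dependence among the covariates together change the exponent by at most a constant factor. For least squares with sub-Gaussian constant $K$, we show that the exponent is exactly $\alpha(\kappa,Kp/n)$.

Our *ridge continuation estimator* rests on two facts. First, the Taylor coefficients of the population ridge path at infinite penalty have unbiased estimators. Their variances are controlled by a complex Gaussian field, whatever the distribution of the data. Second, the nonlinear ridge path extends analytically around zero penalty in all directions outside a thin cusp. The cusp is thin enough to preserve the factor $\sqrt\kappa$ of the linear problem.

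**Paper organization.** Section 2 defines the models. Section 3 constructs the estimator and gives its rate. Section 4 gives the lower bound. Section 5 applies both to GLMs and treatment effects. Section 6 treats least squares. All proofs are in the Appendix.

**Notation.** We write $\|\cdot\|$ for the Euclidean norm on $\mathbb C^p$ and for the operator norm, and $\|u\|_\Sigma=\|\Sigma^{1/2}u\|$. The product $u^\top w$ is bilinear, while $\langle u,w\rangle$ is Hermitian. The coefficient of $x^i$ in $f$ is $[x^i]f$, and $(m)_j=m(m-1)\cdots(m-j+1)$. Positive constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on the fixed numbers $B,M,K$ below. The only exception is Section 6 and its proof.

## 2. Problem Setup

Fix $B>0$ and $K\ge1$. For $\kappa\ge1$, let $\mathcal D(\kappa,K)$ consist of the random vectors $X\in\mathbb R^p$ for which $\Sigma=\mathbb EXX^\top$ satisfies
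$$\kappa^{-1}I\preceq\Sigma\preceq I,\qquad \mathbb Ee^{u^\top X}\le2\exp\big(K\|u\|_\Sigma^2/2\big)\quad\text{for all }u\in\mathbb R^p.\tag{2}$$
The factor $2$ permits an intercept. Fix one of the following models for $Y$ given $t=X^\top\beta$:

- $N(t,1)$;
- Bernoulli with mean $e^t/(1+e^t)$;
- Bernoulli with mean $\mathsf N(t)$, where $\mathsf N$ is the standard normal distribution function;
- Poisson with mean $e^t$.

Let $\mathcal P(p,\kappa)$ be the laws of $(X,Y)$ in that model with $X\in\mathcal D(\kappa,K)$ and $\|\beta\|\le B$. Throughout,
$$\gamma=\max\{p/n,2\},\qquad\Lambda=\frac{\log n}{\sqrt\kappa\log\gamma}.$$

### 2.1 Analytic Estimating Equations

The upper bound holds in a wider setting. Let $O_1,\dots,O_n$ be independent copies of an observation $O$. Let $\psi(o,\theta)\in\mathbb C^p$ be the $\theta$-gradient of a known loss, and let $\phi(o,\theta)\in\mathbb C$ be a known function. Both are entire in $\theta\in\mathbb C^p$ and real for real $\theta$. Put $\Psi(\theta)=\mathbb E\psi(O,\theta)$ and $\Phi(\theta)=\mathbb E\phi(O,\theta)$.

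**Assumption 1.** For some $M\ge1$, there are a real matrix $\kappa^{-1}I\preceq\Sigma\preceq I$ and a vector $\beta\in\mathbb R^p$ with $\|\beta\|\le B$ and $\Psi(\beta)=0$ such that the following hold.

(i) For all $u\in\mathbb C^p$ and all $\theta$ in the tube
$$\mathcal T=\{\theta_0+h:\theta_0\in\mathbb R^p,\ \|\theta_0\|\le B,\ h\in\mathbb C^p,\ \|h\|_\Sigma<1/M\},$$
we have $\mathbb E|u^\top\psi(O,\theta)|^2\le M^2\|u\|_\Sigma^2$ and $\mathbb E|\phi(O,\theta)|^2\le M^2$.

(ii) For real $\theta$ with $\|\theta\|\le B$, the Jacobian satisfies $D\Psi(\theta)\succeq\Sigma/M$.

The target is
$$\tau=v^\top\beta+\Phi(\beta),\qquad v\in\mathbb R^p,\quad\|v\|\le1.$$
Assumption 1 involves only second moments of the score in single directions. It does not require a regression model or any independence among coordinates. By (i) and the mean-value inequality, $\Psi$ and $\Phi$ are holomorphic on $\mathcal T$ and may be differentiated under the expectation. On $\mathcal T$ we also have
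$$\|\Psi\|\le\|\Sigma^{-1/2}\Psi\|\le M,\qquad|\Phi|\le M.\tag{3}$$

## 3. The Ridge Continuation Estimator

The population ridge path solves $\Psi(\theta)+\lambda\theta=0$ and equals $\beta$ at $\lambda=0$. With $s=1/\lambda$, the equation reads $\theta=-s\Psi(\theta)$. It has the unique power series solution
$$\theta=-s\Psi(0)+s^2D\Psi(0)\Psi(0)-\cdots.$$
Define $c_j$ by substituting this series into the target:
$$v^\top\theta+\Phi(\theta)=\sum_{j\ge0}c_js^j.\tag{4}$$

Fix an integer $k\ge0$. Let $\xi(O)$ be the pair of Taylor polynomials of degree $k$ at zero of $\psi(O,\cdot)$ and $\phi(O,\cdot)$. It is a random element of a finite-dimensional real vector space $E$. For $j\le k$, the coefficient $c_j$ is a known polynomial of degree at most $j+1$ in $\mathbb E\xi(O)$.

Polynomials in a mean have unbiased estimators. Write a polynomial as $f(a)=\sum_jf_j[a,\dots,a]$, with $f_j$ symmetric and $j$-linear. For independent, identically distributed $\xi_1,\dots,\xi_m$, put
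$$U[f]=\sum_j\frac1{(m)_j}\sum_{i_1,\dots,i_j\text{ distinct}}f_j[\xi_{i_1},\dots,\xi_{i_j}].\tag{5}$$

We need the value of (4) at $s=\infty$, far outside its disk of convergence. We reach it by a change of variable, a classical device for summing series (see Caliceti et al., 2007). For $|x|<1$, let
$$F(x)=\epsilon\log^4\Big(1+\sqrt{u_0\frac{1-x}{1+x}}\Big)-\frac\ell2,\qquad s(x)=\frac1{F(x)}-\frac1{F(0)},\qquad\ell=\frac{c_*}\kappa.\tag{6}$$
We use principal branches. The constants $\epsilon,u_0,c_*$ depend only on $B,M$ and are chosen in Lemma A.2. Let $x_0\in(0,1)$ be the zero of $F$. Then $x=0$ corresponds to infinite penalty and $x=x_0$ to zero penalty. Define
$$W(x)=\Big(\frac{1-x_0}{1-x}\Big)^4,\qquad b_j=\sum_{i=0}^kx_0^i\,[x^i]\big(Ws^j\big),\qquad\tau_k=\sum_{j=0}^kb_jc_j.\tag{7}$$
We regard $\tau_k$ as a polynomial on $E$, of degree at most $k+1$.

Form $m=2(k+1)$ disjoint blocks of $\lfloor n/m\rfloor$ observations, and let $\xi_1,\dots,\xi_m$ be the block averages of $\xi(O)$. The **ridge continuation estimator** is
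$$\widehat\tau_k=U[\tau_k].$$

### 3.1 Bias–Variance Trade-Off

The first lemma, proved in Appendix A.1, replaces the data by a Gaussian vector. It combines the decomposition of Hoeffding (1948) with the inner product of Bargmann (1961).

**Lemma 1.** Let $\xi_1,\dots,\xi_m$ be independent and identically distributed, with mean $a$ and covariance at most $S$. Let $f$ be a real polynomial of degree at most $D<m$. Choose real vectors $\eta_r$ with $\sum_r\eta_r\eta_r^\top=S/(m-D)$. Put $\zeta=\sum_rz_r\eta_r$, where the $z_r$ are independent standard complex Gaussians. Then $\mathbb EU[f]=f(a)$ and
$$\operatorname{Var}U[f]\le\mathbb E|f(a+\zeta)-f(a)|^2\le\sum_r\mathbb E\big|Df(a+\zeta)[\eta_r]\big|^2.$$

In our application $\zeta$ is a Gaussian random function of $\theta$. Its supremum is of order $\sqrt{p/n}$, even if the empirical score has heavy tails. This gives the following bound, proved in Appendix A.2.

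**Proposition 2.** Under Assumption 1, if $2(k+1)\le n$, then $\operatorname{Var}\widehat\tau_k\le n^{-1}(C_*\gamma)^{k+1}$ for a constant $C_*\ge e$.

The next proposition, proved in Appendix A.3, controls the bias.

**Proposition 3.** Under Assumption 1, $|\mathbb E\widehat\tau_k-\tau|\le C\exp\{-c(k+1)/\sqrt\kappa\}$.

**Remark 1.** For least squares, the ridge path is holomorphic off a segment of the negative axis. This is the source of the factor $\sqrt\kappa$ in Chebyshev approximation. For a nonlinear score there may be singularities off the axis. However, ridge shrinkage moves $\beta$ by only $O(|\lambda|^{1/2})$ in the norm $\|\cdot\|_\Sigma$, and the nonlinearity is quadratic in that norm, as in the self-concordant analysis of Bach (2010). For small $|\lambda|$, singularities are therefore confined to a cusp of angular width $O(|\lambda|^{1/4})$ around the negative axis. The map (6) avoids this cusp and is still quadratic at $x=1$, so $1-x_0\asymp\kappa^{-1/2}$.

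Balancing the two propositions gives the main upper bound, proved in Appendix A.4.

**Theorem 4.** Choose $k+1=\lfloor\log n/(2\log(C_*\gamma))\rfloor$ and put $\widehat\tau=\widehat\tau_k$. If this integer is zero, put $\widehat\tau=0$. Under Assumption 1, for all $n\ge2$, $p\ge1$ and $\kappa\ge1$,
$$\mathbb E(\widehat\tau-\tau)^2\le Ce^{-c\Lambda}.$$

### 3.2 Computation

For a homogeneous polynomial $f$ of degree $j$, polarization gives
$$f[\xi_1,\dots,\xi_j]=\frac1{j!}\sum_{J\subseteq\{1,\dots,j\}}(-1)^{j-|J|}f\Big(\sum_{i\in J}\xi_i\Big).$$
It therefore suffices to evaluate the homogeneous parts of $\tau_k$ at the $2^m$ subset sums of the blocks. In Theorem 4 we have $m\le\log n$, so there are at most $n$ such sums.

In Section 5 the scores depend on $\theta$ only through $X^\top\theta$. Each evaluation then iterates $\theta=-s\Psi(\theta)$ on truncated power series, which needs only matrix–vector products and compositions of scalar series. The estimator uses polynomially many arithmetic operations in $n$ and $p$.

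## 4. Information-Theoretic Lower Bound

The matching bound holds even when the linear predictor is observed exactly. Its proof is in Appendix B.

**Theorem 5.** There are absolute constants $n_0,\kappa_0,c,C$ with the following property. Let $n\ge n_0$, $p\ge2n$, $\kappa\ge\kappa_0$ and $\|v\|=1$. Suppose we observe $(X_i,X_i^\top\beta)$ for $i\le n$, where the $X_i\sim N(0,\Sigma)$ are independent. Then
$$\inf_{\widetilde\tau}\ \sup_{\kappa^{-1}I\preceq\Sigma\preceq I,\ \|\beta\|\le B}\mathbb E(\widetilde\tau-v^\top\beta)^2\ge cB^2e^{-C\Lambda}.$$

**Remark 2.** The proof hides about $\log n/\log\gamma$ small eigenvalues in random directions. The Gaussian mixing law follows Verzelen and Gassiat (2018) and Kong and Valiant (2018). Taking the weights from the residues of a reciprocal filter follows Lu (2026). Our construction differs in having no noise and in being uniform in $p$ and $\kappa$. The absence of noise transfers the bound to every link function.

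## 5. Application to Generalized Linear Models and Treatment Effects

We use $\psi=X\,G(Y,X^\top\theta)$, where $G(y,t)$ for the four models is, in order,
$$t-y,\qquad(1-y)e^{t/2}-ye^{-t/2},\qquad\mathsf N(t)-y,\qquad e^t-y.\tag{8}$$
The logistic likelihood score has complex poles. The second function in (8) comes instead from the exponential loss, which identifies the same coefficient (Friedman, Hastie and Tibshirani, 2000). The next two theorems are proved in Appendix C.

**Theorem 6.** Let $\|v\|=1$. For each of the four models and all $n\ge n_0$, $p\ge2n$ and $\kappa\ge\kappa_0$,
$$ce^{-C\Lambda}\le\inf_{\widetilde\tau}\sup_{P\in\mathcal P(p,\kappa)}\mathbb E_P(\widetilde\tau-v^\top\beta)^2\le Ce^{-c\Lambda}.$$
In particular, along any such sequence the minimax risk tends to zero if and only if $\sqrt\kappa\log(p/n)=o(\log n)$.

Now let $O=(X,A,Y)$, with a binary treatment $A$ and observed outcome $Y=Y(A)$. Assume that the potential outcomes $Y(0),Y(1)$ are integrable and independent of $A$ given $X$.

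**Theorem 7.** Suppose that $X\in\mathcal D(\kappa,K)$, that $\mathbb EY^4\le B$, and that $A$ follows a logistic regression on $X$ with $\|\beta\|\le B$. For all $n\ge2$, $p\ge1$ and $\kappa\ge1$, a difference of two ridge continuation estimators estimates $\mathbb E\{Y(1)-Y(0)\}$ with mean squared error at most $Ce^{-c\Lambda}$.

The outcome regressions in Theorem 7 are unrestricted. We do not claim a matching lower bound for this functional.

## 6. The Exact Exponent for Least Squares

Theorem 6 determines the exponent up to a constant factor. For least squares we can determine it exactly. Recall the exponent of Lu (2026), defined for $\kappa,\gamma'>1$ by
$$\alpha(\kappa,\gamma')=\frac{I(\rho_0)}{I(0)},\qquad I(y)=\int_y^{\rho_1}\frac{dt}{\sqrt{(\rho_1^2-t^2)(1-t^2)}},$$
where
$$\rho_0=\frac{\sqrt{\gamma'}-1}{\sqrt{\gamma'}+1},\qquad\rho_1=\frac{\sqrt{\gamma'}-1+\kappa^{-1}}{\sqrt{\gamma'}+1-\kappa^{-1}}.$$

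Let $\mathcal Q$ contain all laws of $(X,Y)$ with $X\in\mathcal D(\kappa,K)$ and $\mathbb EY^4\le1$. No model for $Y$ is assumed, and $\beta=\Sigma^{-1}\mathbb EXY$. The following theorem is proved in Appendix D. Its constants may depend on $\kappa$, $K$ and the bounds on $Kp/n$.

**Theorem 8.** Fix $\kappa>1$ and $K\ge1$, and suppose $1<\liminf Kp/n\le\limsup Kp/n<\infty$. With $\|v\|=1$ and $\alpha=\alpha(\kappa,Kp/n)$,
$$n^{-\alpha}\lesssim\inf_{\widetilde\tau}\sup_{P\in\mathcal Q}\mathbb E_P(\widetilde\tau-v^\top\beta)^2\lesssim\Big(\frac{\log^2n}n\Big)^{\alpha}.$$

**Remark 3.** The estimator here is the chain $U$-statistic of Chen, Liu and Mukherjee (2024), with a truncation of Lu's filter as its polynomial. The new ingredient is a variance bound with the sharp exponential rate for all designs in (2). A least favorable design, up to the logarithm, is a rescaled Gaussian vector that is set to zero with probability $1-1/K$.

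## References

Bach, F. (2010). Self-concordant analysis for logistic regression. *Electron. J. Stat.* 4, 384–414.

Bargmann, V. (1961). On a Hilbert space of analytic functions and an associated integral transform, Part I. *Comm. Pure Appl. Math.* 14, 187–214.

Bellec, P. C. (2025). Observable adjustments in single-index models for regularized M-estimators with bounded $p/n$. *Ann. Statist.* 53.

Caliceti, E., Meyer-Hermann, M., Ribeca, P., Surzhykov, A. and Jentschura, U. D. (2007). From useful algorithms for slowly convergent series to physical predictions based on divergent perturbative expansions. *Phys. Rep.* 446, 1–96.

Celentano, M. and Wainwright, M. J. (2023). Challenges of the inconsistency regime: novel debiasing methods for missing data models. arXiv:2309.01362.

Chang, W. and Kuchibhotla, A. K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.

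Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.

Crouzeix, M. and Palencia, C. (2017). The numerical range is a $(1+\sqrt2)$-spectral set. *SIAM J. Matrix Anal. Appl.* 38, 649–655.

Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, Vol. I, 317–366.

Friedman, J., Hastie, T. and Tibshirani, R. (2000). Additive logistic regression: a statistical view of boosting. *Ann. Statist.* 28, 337–407.

Hoeffding, W. (1948). A class of statistics with asymptotically normal distribution. *Ann. Math. Statist.* 19, 293–325.

Hsu, D., Kakade, S. M. and Zhang, T. (2012). A tail inequality for quadratic forms of subgaussian random vectors. *Electron. Commun. Probab.* 17.

Koltchinskii, V. (2022). Estimation of smooth functionals in high-dimensional models: bootstrap chains and Gaussian approximation. *Ann. Statist.* 50, 2386–2415.

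Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. *NeurIPS* 31.

Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.

Maleki, A. et al. (2026). High-dimensional statistics: reflections on progress and open problems. arXiv:2605.05076.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2, 335–421.

Sur, P. and Candès, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. *PNAS* 116, 14516–14525.

Tan, Z. (2020). Regularized calibrated estimation of propensity scores with model misspecification and high-dimensional data. *Biometrika* 107, 137–158.

Vershynin, R. (2018). *High-Dimensional Probability*. Cambridge University Press.

Verzelen, N. and Gassiat, E. (2018). Adaptive estimation of high-dimensional signal-to-noise ratios. *Bernoulli* 24, 3683–3710.

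# Appendix

## A. Proofs of Upper Bounds

### A.1 The Gaussian Comparison

*Proof of Lemma 1.* Substituting $\xi_i=a+(\xi_i-a)$ in (5) gives
$$U[f]=f(a)+\sum_{j=1}^D\frac1{(m)_j}\sum_{i_1<\dots<i_j}D^jf(a)[\xi_{i_1}-a,\dots,\xi_{i_j}-a].$$
The summands are centered and mutually orthogonal. Let $H_j$ be the Hilbert–Schmidt norm of the form $D^jf(a)[S^{1/2}\,\cdot,\dots,S^{1/2}\,\cdot]$. Each summand of order $j$ has second moment at most $H_j^2$. Hence
$$\operatorname{Var}U[f]\le\sum_{j=1}^D\binom mj\frac{H_j^2}{(m)_j^2}\le\sum_{j=1}^D\frac{H_j^2}{j!\,(m-D)^j}.$$
The monomials $z^\nu$ are orthogonal, with $\mathbb E|z^\nu|^2=\nu!$. The last sum therefore equals $\mathbb E|f(a+\zeta)-f(a)|^2$. Multiplying its $j$th term by $j$ gives $\sum_r\mathbb E|\partial_{z_r}f(a+\zeta)|^2$, which proves the second inequality. ∎

### A.2 The Variance

*Proof of Proposition 2.* Put $r_0=1/(4M)$. An element $\xi$ of the complexification of $E$ is a polynomial map $\mathbb C^p\to\mathbb C^{p+1}$. Define $\|\xi\|_E=\sup_{\|\theta\|\le r_0}\|\xi(\theta)\|$.

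*Growth of the polynomial.* Let $\xi=(\Psi',\Phi')$ satisfy $\|\xi\|_E\le A$, where $A\ge1$. Cauchy's estimate gives $\|D\Psi'\|\le2A/r_0$ on the ball of radius $r_0/2$. For $|s|\le r_0/(4A)$, the map $\theta\mapsto-s\Psi'(\theta)$ is thus a contraction of that ball. Its fixed point is holomorphic in $s$. Applying Cauchy's estimate to (4),
$$|c_j(\xi)|\le(r_0+A)(4A/r_0)^j.$$

Lemma A.2 gives $F(0)\ge4$. Hence $|s(x)|\le1$ and $|W(x)|\le16$ on a disk about zero whose radius depends only on $B,M$. This gives $|b_j|\le C^{k+1}$, and so $|\tau_k(\xi)|\le\{C(1+\|\xi\|_E)\}^{k+1}$. One more application of Cauchy's estimate yields
$$|D\tau_k(\xi)[\eta]|\le\{C(1+\|\xi\|_E)\}^{k+1}\|\eta\|_E.\tag{9}$$

*The Gaussian field.* Let $u\in\mathbb C^{p+1}$ with $\|u\|\le1$. By Assumption 1(i), the function $u^\top(\psi,\phi)(O,\theta)$ has $L^2$ norm at most $2M$ when $\|\theta\|<1/M$. Its homogeneous Taylor term of degree $j$ therefore has $L^2$ norm at most $2M(M\|\theta\|)^j$. Summing over $j\le k$,
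$$\|u^\top\xi(O)(\theta)\|_{L^2}\le4M\qquad\text{for }\|\theta\|\le2r_0.\tag{10}$$
By Cauchy's estimate, $(u,\theta)\mapsto u^\top\xi(O)(\theta)$ is $C$-Lipschitz into $L^2$ on $\{\|u\|\le1,\ \|\theta\|\le r_0\}$.

Apply Lemma 1 with $D=k+1$, $a=\mathbb E\xi(O)$ and $S=\mathbb E[\xi(O)\xi(O)^\top]/\lfloor n/m\rfloor$. Since $\lfloor n/m\rfloor(m-D)\ge n/4$, every complex linear functional $l$ satisfies
$$\mathbb E|l(\zeta)|^2=\sum_r|l(\eta_r)|^2\le\frac4n\,\mathbb E|l(\xi(O))|^2.$$
Together with (10), this gives
$$\Big\|\sum_rt_r\eta_r\Big\|_E\le8M\|t\|/\sqrt n\qquad\text{for all complex vectors }t.\tag{11}$$

The norm $\|\zeta\|_E$ is the supremum of the real Gaussian process $\operatorname{Re}u^\top\zeta(\theta)$. Its index set is bounded and has real dimension $4p+2$. Its $L^2$ increments are at most $Cn^{-1/2}$ times the Euclidean distance. The Sudakov–Fernique inequality, with a linear Gaussian process for comparison, gives $\mathbb E\|\zeta\|_E\le C\sqrt{p/n}$. Gaussian concentration and (11) then give
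$$\big(\mathbb E\|\zeta\|_E^m\big)^{1/m}\le C\sqrt{(p+m)/n}\le C\sqrt\gamma.$$
See Vershynin (2018, Chapters 5 and 7) for both tools.

*Conclusion.* We have $\|a\|_E\le4M$ by (10). By (9) and (11),
$$\sum_r|D\tau_k(a+\zeta)[\eta_r]|^2\le\frac{64M^2}n\{C(1+4M+\|\zeta\|_E)\}^{2(k+1)}.$$
Take expectations and apply Lemma 1. ∎

### A.3 Continuation of the Ridge Path

Let $0<\ell\le1/(M\kappa)$. For $\lambda\in\mathbb C$, define the continuous functions
$$\sigma(\lambda)=\min_{\ell\le a\le M^2}\frac{|a+\lambda|}{a+|\lambda|},\qquad\omega(\lambda)=\big|\lambda-|\lambda|\big|\min\{|\lambda|^{-1/2},|\lambda|^{-2}\},$$
with $\omega(0)=0$. Set $\sigma(\infty)=1$ and $\omega(\infty)=0$. We will use the elementary inequality
$$|b+\rho e^{i\varphi}|\ge(b+\rho)\cos(\varphi/2)\qquad(b,\rho\ge0,\ |\varphi|\le\pi).\tag{12}$$

**Lemma A.1.** There are $\epsilon_0\in(0,1)$, $R\ge1$ and $C$, depending only on $B,M$, with the following properties. The open subset $\Omega=\{\omega<\epsilon_0\sigma^2\}$ of the Riemann sphere contains $0$ and $\{|\lambda|\ge R\}$. There is a holomorphic map $\theta:\Omega\to\mathcal T$ with $\theta(0)=\beta$, $\theta(\infty)=0$ and
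$$\Psi(\theta(\lambda))+\lambda\theta(\lambda)=0,\qquad\|\theta(\lambda)\|\le B+C\sqrt\kappa\,\omega(\lambda)/\sigma(\lambda).$$

*Proof. The real path.* On the real ball $\|\theta\|\le B$, the map $\Psi$ is the gradient of a strongly convex function. For $\rho>0$, add $\rho\|\theta\|^2/2$ to this function and let $\theta_\rho$ be the minimizer over the ball. Then $\Psi(\theta_\rho)+(\rho+\nu)\theta_\rho=0$, with $\nu\ge0$, and $\nu=0$ unless $\|\theta_\rho\|=B$.

Monotonicity of $\Psi$ gives $\theta_\rho^\top(\theta_\rho-\beta)\le0$. If $\|\theta_\rho\|=B$, this forces $\theta_\rho=\beta$ and then $\beta=0$, a contradiction. So $\Psi(\theta_\rho)+\rho\theta_\rho=0$. By (3), $\|\theta_\rho\|\le\min\{B,M/\rho\}$. Put $\theta_0=\beta$. Strong monotonicity shows that $\rho\mapsto\theta_\rho$ is continuous on $[0,\infty)$.

*A contraction.* Fix a finite $\lambda$ with $\sigma=\sigma(\lambda)>0$. Put $\rho=|\lambda|$ and $H=D\Psi(\theta_\rho)$, and let
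$$N(h)=\Psi(\theta_\rho+h)-\Psi(\theta_\rho)-Hh.$$
By (3), the map $w\mapsto\Sigma^{-1/2}\Psi(\theta_\rho+\Sigma^{-1/2}w)$ is bounded by $M$ on $\|w\|<1/M$. Cauchy's estimates give $H\preceq M^2\Sigma$ and
$$\|\Sigma^{-1/2}DN(h)\Sigma^{-1/2}\|\le16M^3\|h\|_\Sigma\qquad\text{for }\|h\|_\Sigma\le1/(4M).$$
Since $H\succeq\Sigma/M$, the spectrum of $H$ lies in $[\ell,M^2]$. The spectral theorem gives
$$\|\Sigma^{1/2}(H+\lambda)^{-1}\Sigma^{1/2}\|\le\frac M\sigma,\qquad\|\Sigma^{1/2}(H+\lambda)^{-1}\|\le\frac1\sigma\min\Big\{\sqrt{\frac M\rho},\frac1\rho\Big\}.$$

The point $\theta_\rho+h$ solves the ridge equation at $\lambda$ exactly when $h$ is a fixed point of
$$\mathcal G(h)=-(H+\lambda)^{-1}\{(\lambda-\rho)\theta_\rho+N(h)\}.$$
Let $C_0=\max\{16M^4,B\sqrt M\}$. The preceding bounds show that $\|\mathcal G(0)\|_\Sigma\le C_0\omega/\sigma$. They also show that $\mathcal G$ is $\frac12$-Lipschitz in $\|\cdot\|_\Sigma$ on the ball $\|h\|_\Sigma\le\sigma/(2C_0)$.

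Set $\epsilon_0=1/(4C_0^2)$. If $\lambda\in\Omega$, then $\mathcal G$ has a unique fixed point $h$ in this ball, and
$$\|h\|_\Sigma\le2C_0\omega/\sigma<\sigma/(2C_0).$$
Define $\theta(\lambda)=\theta_\rho+h$. It lies in $\mathcal T$, and its norm bound follows from $\|h\|\le\sqrt\kappa\|h\|_\Sigma$. At $\lambda=0$ the fixed point is $h=0$.

*Holomorphy.* The Jacobian $D\Psi(\theta(\lambda))+\lambda=(H+\lambda)(I-D\mathcal G(h))$ is invertible. The implicit function theorem gives a holomorphic solution for $\lambda'$ near $\lambda$. Since $\theta_{|\lambda'|}$ and $\sigma(\lambda')$ are continuous, this solution stays in the uniqueness ball for $\lambda'$. It therefore equals $\theta(\lambda')$.

For $|\lambda|\ge2M^2$ we have $\sigma\ge1/3$ and $\omega\le2/|\lambda|$, which gives $R$. Finally, $\|\theta(\lambda)\|\le M/|\lambda|$ by (3), so the singularity at infinity is removable. ∎

**Lemma A.2.** The constants in (6) can be chosen so that $\ell\le1/(M\kappa)$, $F(0)\ge4$, and the following hold.

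(i) The meromorphic function $\lambda(x)=1/s(x)$ maps the unit disk into $\Omega$.

(ii) $1-x_0\asymp\kappa^{-1/2}$.

(iii) On the circle $|x|=x_1:=(1+x_0)/2$, we have $\omega(\lambda(x))/\sigma(\lambda(x))\le C\sqrt\kappa\,|1-x|^2$.

*Proof.* We choose a small $\delta\in(0,1/2]$ first, and then a small $\epsilon\in(0,1]$. Set $c_*=\delta/(2M)$, so that $\ell\le\delta/2$. Define $u_0$ by $\epsilon\log^4(1+\sqrt{u_0})=4R+1$, so that $F(0)\ge4R$. Write
$$u=u_0\frac{1-x}{1+x},\qquad L=\log(1+\sqrt u),\qquad P=\epsilon L^4,\qquad F=P-\ell/2.$$

*The argument of $L$.* Since $\operatorname{Re}u>0$, we have $|\arg\sqrt u|<\pi/4$. The formula $L=\int_0^1(t+u^{-1/2})^{-1}dt$ gives
$$|L|\le|u|^{1/2},\qquad|\arg L|\le\tfrac12|\arg u|.\tag{13}$$
Write $L=y_1+iy_2$, where $y_1>0$ and $|y_2|<\pi/4$. The condition $|\arg(e^L-1)|<\pi/4$ reads $\cos y_2-|\sin y_2|>e^{-y_1}$. Its left side is at most $1-|y_2|$. Thus $|y_2|<1-e^{-y_1}\le y_1/(1+y_1/2)$. Since $y_1\ge|L|/\sqrt2$,
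$$\tan|\arg L|\le(1+|L|/3)^{-1}.\tag{14}$$
Hence $\cos(2\arg L)\ge1-\tan|\arg L|\ge\frac14\min\{1,|L|\}$.

For $a\ge\ell$ we have $a+|F|\le3(a-\ell/2+|P|)$. Applying (12) to $a+F=(a-\ell/2)+P$ gives
$$\sigma(F)\ge\tfrac13\cos(2\arg L)\ge\tfrac1{12}\min\{1,|L|\}.\tag{15}$$
If $|P|\le\ell/4$, then $|F|\le3\ell/4$ and $\sigma(F)\ge1/7$. Otherwise $|F|\le3|P|$. In both cases,
$$\sigma(F)\ge\tfrac1{16}\min\{1,(|F|/\epsilon)^{1/4}\}.\tag{16}$$

*Part (i) when $|F|\le\delta$.* Since $\lambda=F/(1-F/F(0))$, we have $|\lambda|\le2|F|$ and $|\lambda-F|\le2|F|^2$. For small $\delta$, (16) gives $4|F|\le\sigma(F)$. Therefore
$$\sigma(\lambda)\ge\tfrac12\{\sigma(F)-2|F|\}\ge\tfrac14\sigma(F),\qquad\omega(\lambda)\le3|F|^{1/2}.\tag{17}$$
By (16) and (17), $\omega/\sigma^2\le3\cdot64^2\max\{\delta,\epsilon\}^{1/2}$. This is below $\epsilon_0$ when $\delta$ and $\epsilon$ are small.

*Part (i) when $|F|>\delta$.* We use the following fact. If $|\arg w|\le\vartheta\le1/2$ and $0\le t\le|w|/3$, then $|\arg(w-t)|\le2\vartheta$.

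Here $|P|\ge3\delta/4$, so $\ell/2\le|P|/3$. By (14), $|\arg P|\le\vartheta:=12(2\epsilon/\delta)^{1/4}$. Take $\epsilon$ so small that $\vartheta<\epsilon_0/16$. Then $|\arg F|\le2\vartheta$.

If $|s|\le1/R$, then $\lambda\in\Omega$ by Lemma A.1. Otherwise $|1/F|\ge3/(4R)\ge3/F(0)$, and so $|\arg\lambda|=|\arg s|\le4\vartheta$. This gives $\sigma(\lambda)\ge1/2$ by (12), and $\omega(\lambda)\le4\vartheta<\epsilon_0/4$. Again $\lambda\in\Omega$.

*Part (ii).* On $[0,1)$ the function $F$ decreases from a positive value to $-\ell/2$. At its zero, $\log(1+\sqrt u)=(\ell/(2\epsilon))^{1/4}$, so $u\asymp\sqrt\ell$. Hence $1-x_0=2u/(u_0+u)\asymp\kappa^{-1/2}$.

*Part (iii).* On this circle $|1-x|\ge1-x_1\gtrsim\sqrt\ell$. Suppose first that $|1-x|\le c$ for a small constant $c$. Then (13) gives $|F|\le|u|^2+\ell/2$, which is at most both $\delta$ and $C|1-x|^2$. By (13), (15) and (17),
$$\sigma(\lambda)\ge\frac{\cos(\arg u)}{12}=\frac{1-|x|^2}{12|1-x^2|}\gtrsim\frac1{\sqrt\kappa\,|1-x|},\qquad\omega(\lambda)\lesssim|1-x|.$$
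This proves (iii) in that case. If $|1-x|>c$, use $\omega/\sigma\le\epsilon_0$. ∎

*Proof of Proposition 3.* By Lemmas A.1 and A.2, the function
$$f(x)=v^\top\theta(\lambda(x))+\Phi(\theta(\lambda(x)))$$
is holomorphic on the unit disk, and $f(x_0)=\tau$. Near zero it equals $\sum_jc_js(x)^j$. Write $Wf=\sum_ia_ix^i$. Since $s(0)=0$ and $W(x_0)=1$, Lemma 1 and (7) give
$$\mathbb E\widehat\tau_k=\sum_{i\le k}a_ix_0^i,\qquad\tau=\sum_{i\ge0}a_ix_0^i.$$

On $|x|=x_1$, the two lemmas and (3) give $|f(x)|\le C\kappa|1-x|^2$. Thus $|Wf|\le C\kappa^{-1}|1-x|^{-2}$ there. The average of $|1-x|^{-2}$ over this circle is $(1-x_1^2)^{-1}\le C\sqrt\kappa$. Consequently $|a_i|\le C\kappa^{-1/2}x_1^{-i}$. Since $x_0\le x_1^2$,
$$|\mathbb E\widehat\tau_k-\tau|\le C\kappa^{-1/2}\sum_{i>k}x_1^i\le Cx_1^{k+1}\le Ce^{-c(k+1)/\sqrt\kappa}.\qquad∎$$

### A.4 The Estimation Rate

*Proof of Theorem 4.* If the chosen integer is zero, then $\Lambda\le C$, and $|\tau|\le B+M$ proves the claim. Otherwise $2(k+1)\le\log n$ and $k+1\ge c\log n/\log\gamma$. Propositions 2 and 3 bound the mean squared error by $n^{-1/2}+Ce^{-c\Lambda}$. The first term is absorbed into the second, because $\Lambda\le\log n/\log2$. ∎

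## B. Proof of the Lower Bound

*Proof of Theorem 5.* By rotation we may take $v=e_1$. Put $d=p-1$. Let $a\in(0,1/4]$ and $1\le k\le C\log n$; both are chosen below. All constants in this section are absolute.

*Spectral weights.* Let $T_k$ be the Chebyshev polynomial of degree $k$, and put
$$Q(\mu)=T_k\Big(\frac{a+1/2-2\mu}{1/2-a}\Big),\qquad t_j=\frac{(2j-1)\pi}{2k}\quad(1\le j\le k).$$
The zeros of $Q$ are $\lambda_j=a+(1/2-a)\sin^2(t_j/2)$. The residues $r_j=1/Q'(\lambda_j)$ satisfy $|r_j|=(1/2-a)\sin(t_j)/(2k)$. Define
$$w_j=ar_j/\lambda_j^2,\qquad D_j=\lambda_j^{-1}-1,\qquad\Delta=1/Q(0).$$
We claim that
$$\sum_j|w_j|\le C,\qquad\sum_j|w_j|\lambda_j\ge\frac a{2\pi},\qquad e^{-4k\sqrt a}\le\Delta\le1.\tag{18}$$

For the first bound, use $\lambda_j\ge a+t_j^2/40$. Since $t_j\le t\le3t_j$ on $[t_j,t_j+\pi/k]$,
$$|w_j|\le\frac1{4\pi}\int_{t_j}^{t_j+\pi/k}\frac{at\,dt}{(a+t^2/360)^2}.$$
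The same integral over $(0,\infty)$ equals $180$. The second bound follows from $\lambda_j\le1/2$ and $\sum_j\sin t_j\ge2k/\pi$. The third follows from $1\le(1+2a)/(1-2a)\le\cosh(4\sqrt a)$.

Put $m_j(x)=x/(1+D_jx)$ and $\mu(x)=x/(x-1)$, so that $m_j(x)=\mu\lambda_j/(\mu-\lambda_j)$. The expansion $1/Q(\mu)=\sum_jr_j/(\mu-\lambda_j)$ gives
$$a\Delta+\sum_jw_jm_j(x)=\frac a{Q(\mu(x))}\qquad(x>0),\tag{19}$$
where the right side is zero at $x=1$.

*The two experiments.* Draw $\mathbf Z\in\mathbb R^{n\times d}$ and $V=(V_1,\dots,V_k)\in\mathbb R^{d\times k}$ from the joint density proportional to
$$\exp\Big\{-\frac12\operatorname{tr}\mathbf Z\mathbf Z^\top-\frac12\sum_jD_j\|\mathbf ZV_j\|^2-\frac d2\sum_j\|V_j\|^2\Big\}.$$
Given $V$, the rows of $\mathbf Z$ are independent $N(0,\Sigma_V)$, where $\Sigma_V^{-1}=I+\sum_jD_jV_jV_j^\top$. Given $\mathbf Z$, the columns $V_j$ are independent $N(0,(dI+D_j\mathbf Z^\top\mathbf Z)^{-1})$.

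Let $\vartheta_j=\sqrt{|w_j|}$ and $\vartheta_j'=\operatorname{sign}(w_j)\sqrt{|w_j|}$. With an independent $\varepsilon\sim N(0,I_n)$, define
$$\mathbf U=\mathbf ZV\vartheta+\sqrt a\,\varepsilon,\qquad\mathbf Y=\mathbf ZV\vartheta'+\Delta\sqrt a\,\varepsilon=\Delta\mathbf U+\mathbf ZV(\vartheta'-\Delta\vartheta).$$
Under the two hypotheses, the design is $C_1^{-1/2}(\pm\mathbf U,\mathbf Z)$ and the response is $c_1B\,\mathbf Y$. Given $V$, this is a noiseless Gaussian regression, with first coefficient $\pm c_1BC_1^{1/2}\Delta$.

*Support of the priors.* Given $\mathbf Z$, the vector $Vy$ is centered Gaussian with covariance at most $I/d$, for every unit $y\in\mathbb R^k$. A $\frac12$-net of the sphere gives $\mathbb P(\|V\|>4)\le5^ke^{-d/2}$.

Fix $V$ with $\|V\|\le4$. The covariance form of a row of $(\mathbf U,\mathbf Z)$, evaluated at $(y_1,y)$, is at most $ay_1^2+\|y_1V\vartheta+y\|^2$. Its precision form is
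$$y^\top\Sigma_V^{-1}y+a^{-1}(y_1-y^\top V\vartheta)^2.$$
By (18) and $D_j\le1/a$, there is a constant $C_1\ge1$ for which this row has covariance between $(a/C_1)I$ and $C_1I$. Set $a=C_1^2/\kappa$ and $\kappa_0=4C_1^2$. The design covariance then has spectrum in $[\kappa^{-1},1]$. A small constant $c_1$ ensures $\|\beta\|\le B$.

*The sample spectrum.* We have $\Pi\preceq\Sigma_V\preceq I$, where $\Pi$ projects onto a $(d-k)$-dimensional subspace orthogonal to the columns of $V$. For a standard Gaussian $n\times d'$ matrix with $d'\ge n$, each of the events $s_{\max}>\sqrt{d'}+\sqrt n+t$ and $s_{\min}<\sqrt{d'}-\sqrt n-t$ has probability at most $e^{-t^2/2}$ (Davidson and Szarek, 2001). Apply this with $d'=d$ and $d'=d-k$, taking $t=\sqrt n/20$.

For $n\ge n_0$, with probability at least $1-2e^{-n/800}$, every eigenvalue $x$ of $\mathbf S=\mathbf Z\mathbf Z^\top/d$ satisfies
$$|\sqrt x-1|\le1.11/\sqrt\gamma<0.8.$$
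For such $x$, we have $x\ge1/25$ and $|\mu(x)|\ge\sqrt\gamma/100$. Since $\mu(x)\notin[0,1]$, its distance from $[a,1/2]$ is at least $\sqrt\gamma/200$. Using $|T_k(y)|\ge|y|^k$ for real $|y|\ge1$, we obtain
$$|Q(\mu(x))|\ge(1+\sqrt\gamma/50)^k\ge\gamma^{ck}.$$
Choose $k=\lceil\log n/(c\log\gamma)\rceil$, so that $|Q(\mu(x))|\ge n$.

*Total variation.* The law of $\mathbf Z$ is the same under both hypotheses. Given $\mathbf Z$, the vectors $\mathbf ZV_j$ are independent $N(0,m_j(\mathbf S))$. In an eigenbasis of $\mathbf S$, the pair $(\mathbf U,\mathbf Y)$ thus splits into $n$ independent centered bivariate Gaussians.

At the eigenvalue $x$, the covariance is given by (19). Both variances are at least
$$\sum_j|w_j|m_j(x)\ge\min\{x,1\}\sum_j|w_j|\lambda_j\ge ca.$$
On the spectral event, each correlation $\varrho$ therefore satisfies $|\varrho|\le C/n$. The two hypotheses differ only in the signs of these correlations. Each pair contributes $2\varrho^2/(1-\varrho^2)$ to the Kullback–Leibler divergence, so the conditional divergence is at most $C/n$.

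Now condition the prior of $V$ on $\|V\|\le4$. By Pinsker's inequality, the two data laws are within total variation
$$Cn^{-1/2}+2e^{-n/800}+2\cdot5^ke^{-d/2}\le1/2.$$
Le Cam's two-point method bounds the risk below by $cB^2\Delta^2$. By (18),
$$\Delta^2\ge e^{-8k\sqrt a}\ge e^{-C(\Lambda+1)}.\qquad∎$$

## C. Proofs of the Applications

**Lemma C.1.** Let $X\in\mathcal D(\kappa,K)$, $\mathbb EY^4\le C$ and $\|\beta\|\le B$. Let $\psi=X\,G(O,X^\top\theta)$ and $\phi=G_0(O,X^\top\theta)$, with $\Psi(\beta)=0$. Suppose that $G$ and $G_0$ are entire in $t$, real for real $t$, and satisfy
$$|G(O,t)|+|G_0(O,t)|\le C(1+|Y|)\exp\{|t|+(\operatorname{Im}t)^2\}.$$
Suppose also that $\mathbb E[\partial_tG(O,t)\mid X]\ge0$ for real $t$. Finally, suppose that for each $T$ this conditional mean is at least some $c_T>0$ when $|t|,|X^\top\beta|\le T$. Then Assumption 1 holds, with $M$ independent of $p$ and $\kappa$.

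*Proof.* Replacing $u$ in (2) by a Gaussian multiple of $u$ and integrating gives
$$\mathbb Ee^{y(u^\top X)^2/2}\le2(1-yK\|u\|_\Sigma^2)^{-1/2}\qquad(0\le yK\|u\|_\Sigma^2<1).$$
In particular, $\|u^\top X\|_{L^8}\le C\|u\|_\Sigma$.

For $\theta\in\mathcal T$ we have $\|\operatorname{Re}\theta\|_\Sigma\le B+1$ and $\|\operatorname{Im}\theta\|_\Sigma\le1/M$. If $M^2\ge64K$, then $t=X^\top\theta$ satisfies $\mathbb E\exp\{8|t|+8(\operatorname{Im}t)^2\}\le C$, with $C$ independent of $M$. Hölder's inequality with exponents $4,2,4$ proves (i) for large $M$.

For (ii), let $\theta$ be real with $\|\theta\|\le B$. The event $\mathcal E=\{|X^\top\theta|,|X^\top\beta|\le T\}$ has $\mathbb P(\mathcal E^c)\le2B^2/T^2$. By the Cauchy–Schwarz inequality,
$$u^\top D\Psi(\theta)u\ge c_T\,\mathbb E[(u^\top X)^2\mathbf 1_{\mathcal E}]\ge c_T(1-C/T)\|u\|_\Sigma^2.$$
Take $T=2C$ and enlarge $M$. ∎

*Proof of Theorem 6.* Each function in (8) has conditional mean zero at $t=X^\top\beta$ and has the required positive derivative. The growth bound is clear, except for the probit model. There it follows from $|\mathsf N(y_1+iy_2)|\le1+|y_2|e^{y_2^2/2}$. In all four models, $\mathbb EY^4\le C$ by (2). Lemma C.1 with $G_0=0$, followed by Theorem 4, gives the upper bound.

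For the lower bound, centered Gaussian designs with spectrum in $[\kappa^{-1},1]$ belong to $\mathcal D(\kappa,K)$. In each model, $Y_i$ can be generated from $X_i^\top\beta$ by a known Markov kernel. Any estimator in the model thus yields an estimator with the same risk in the experiment of Theorem 5. ∎

*Proof of Theorem 7.* We use the calibration equation of Tan (2020). Take $v=0$ and
$$G=1-A-Ae^{-t},\qquad G_0=AY(1+e^{-t}).$$
Write $\pi(X)=\mathbb P(A=1\mid X)$. Since $1+e^{-X^\top\beta}=1/\pi(X)$, we have $\Psi(\beta)=0$ and $\Phi(\beta)=\mathbb EY(1)$. Also $\mathbb E[\partial_tG\mid X]=\pi(X)e^{-t}$. Lemma C.1 and Theorem 4 apply. Replacing $(A,\beta)$ by $(1-A,-\beta)$ treats $\mathbb EY(0)$. ∎

## D. Proof of the Exact Exponent

We use three known results. The first two hold for fixed $\kappa>1$ and for $\gamma'$ in a compact subset of $(1,\infty)$.

**(F1)** (Lu, 2026, Section 3.1 and its appendix.) For small $\delta>0$, there are $h\asymp1$ and $\alpha_\delta=\alpha(\kappa,\gamma')+O(\delta)$ with the following property. For every integer $J\ge1$, there is a function $g_J$, holomorphic near the disk $|x-1|\le\sqrt{\gamma'}(1+\delta)$ and real on its real diameter, with $g_J(0)=1$. It satisfies $|g_J|\le2e^{-Jh\alpha_\delta}$ on $[\kappa^{-1},1]$ and $|g_J|\le2e^{Jh(1-\alpha_\delta)}$ on the disk.

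**(F2)** (Lu, 2026, Section 5.) Consider the Gaussian linear model with $n'$ observations, $p=\gamma'n'$ and $\kappa^{-1}I\preceq\Sigma\preceq I$. Suppose $\|\beta\|$ and the noise level are bounded by any fixed positive constants. Then the minimax risk for $v^\top\beta$ is $\gtrsim n'^{-\alpha(\kappa,\gamma')}$.

**(F3)** (Crouzeix and Palencia, 2017.) For a bounded operator $T$ on a Hilbert space and a polynomial $q$, the norm $\|q(T)\|$ is at most $1+\sqrt2$ times the supremum of $|q|$ on the numerical range of $T$.

### D.1 Multiplication by a Complex Gaussian Matrix

Let $\widetilde X=\Sigma^{-1/2}X$. As in Lemma C.1, $\|u^\top\widetilde X\|_{L^4}\le C\|u\|$, and hence $\mathbb E\|\widetilde X\|^4\le Cp^2$.

Following Hsu, Kakade and Zhang (2012), integrate (2) over a Gaussian $u$. This gives $\mathbb E\exp\{y\|\widetilde X\|^2/(2K)\}\le2(1-y)^{-p/2}$ for $0\le y<1$. The choice $y=1/(2\sqrt p)$ shows that $(\|\widetilde X\|^2-Kp)_+$ has $L^2$ norm at most $C\sqrt p$. By the Cauchy–Schwarz inequality,
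$$\mathbb E\big[\|\widetilde X\|^2\widetilde X\widetilde X^\top\big]\preceq(Kp+C\sqrt p)I.\tag{20}$$

Let $1\le D\le n/2$. Let $(e_r)$ be a real orthonormal basis of the subspace of $L^2(P)$ spanned by the entries of $XX^\top$ and $XY$. Put
$$\Xi=\frac1{\sqrt{n-D}}\sum_rz_r\,\mathbb E[e_rXX^\top],\qquad\chi=\frac1{\sqrt{n-D}}\sum_rz_r\,\mathbb E[e_rXY].$$
Then $(\Xi,\chi)$ is the vector $\zeta$ of Lemma 1 for $\xi=(XX^\top,XY)$, with $m=n$ and with $S$ the second-moment matrix of $\xi$. Let $\mathcal H$ be the Hilbert space of $\mathbb C^p$-valued polynomials in $z$ of degree at most $D$. Write $\|\cdot\|_2$ for the $L^2$ norm in $z$.

**Lemma D.1.** For $\mathsf f\in\mathcal H$ and $u\in\mathbb C^p$,
$$\|\Sigma^{-1/2}\Xi\Sigma^{-1/2}\mathsf f\|_2^2\le\frac{Kp+CD\sqrt p}{n-D}\|\mathsf f\|_2^2,\qquad\|u^\top\Xi\,\mathsf f\|_2^2\le\frac{CD}n\|u\|^2\|\mathsf f\|_2^2.$$

*Proof.* The adjoint of multiplication by $z_r$ is $\partial_r$, and $\partial_tz_r=z_r\partial_t+\mathbf 1_{\{r=t\}}$. For any matrices $B_r$, it follows that
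$$\Big\|\sum_rz_rB_r\mathsf f\Big\|_2^2=\sum_r\|B_r\mathsf f\|_2^2+\sum_{r,t}\mathbb E\langle B_r\partial_t\mathsf f,B_t\partial_r\mathsf f\rangle.\tag{21}$$
We also have $\sum_t\|\partial_t\mathsf f\|_2^2\le D\|\mathsf f\|_2^2$.

For the first claim, take $B_r=\mathbb E[e_r\widetilde X\widetilde X^\top]$. Then $\sum_rB_r^2$ is the matrix in (20), which bounds the first sum in (21).

For the second sum, let $y_t\in\mathbb C^p$ be fixed vectors and put $\mathsf y=\sum_te_ty_t$. Use primes for an independent copy of the observation. Orthonormality gives
$$\sum_{r,t}\langle B_ry_t,B_ty_r\rangle=\mathbb E\big\langle\widetilde X\widetilde X^\top\mathsf y',\ \widetilde X'\widetilde X'^\top\mathsf y\big\rangle.$$
The integrand has modulus at most $|\widetilde X^\top\widetilde X'|\,|\widetilde X^\top\mathsf y'|\,|\widetilde X'^\top\mathsf y|$, and it vanishes if $\widetilde X$ or $\widetilde X'$ is zero. Apply the arithmetic–geometric mean inequality to the last two factors, with weight $\|\widetilde X\|/\|\widetilde X'\|$. By symmetry, the expectation has modulus at most
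$$\mathbb E\Big[\frac{|\widetilde X^\top\widetilde X'|}{\|\widetilde X'\|}\,\|\widetilde X\|\,|\widetilde X^\top\mathsf y'|^2\Big]\le C\sqrt p\,\mathbb E\|\mathsf y'\|^2=C\sqrt p\sum_t\|y_t\|^2.$$
The inequality is Hölder's, with exponents $4,4,2$, applied conditionally on the primed copy. Taking $y_t=\partial_t\mathsf f(z)$ and integrating in $z$ proves the first claim.

For the second claim, take $B_r=u^\top\mathbb E[e_rXX^\top]$. Then
$$\sum_r|B_ry|^2=\mathbb E|u^\top X|^2|X^\top y|^2\le C\|u\|^2\|y\|^2.$$
By the Cauchy–Schwarz inequality, the second sum in (21) is at most $\sum_{r,t}\|B_r\partial_t\mathsf f\|_2^2\le CD\|u\|^2\|\mathsf f\|_2^2$. ∎

### D.2 The Upper and Lower Bounds

*Proof of Theorem 8.* Put $\gamma'=Kp/n$, $\delta=1/\log n$ and $D=\lceil C\log^2n\rceil$. Let $R_1=\sqrt{\gamma'}(1+\delta/2)$.

*The estimator.* Take $g_J$ from (F1), with $J=\lfloor\log(n/D)/(2h)\rfloor$. It is bounded by $2\sqrt n$ on its disk. If the constant in $D$ is large, its Taylor polynomial of degree $D$ at $x=1$ has error at most $1/n$ on $|x-1|\le R_1$. Adjust the constant term to obtain a real polynomial $g$ with $g(0)=1$. Put
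$$q(x)=\frac{1-g(x)}x,\qquad f(A,b)=v^\top q(A)b.$$
The estimator is $U[f]$, computed from $\xi_i=(X_iX_i^\top,X_iY_i)$ for $i\le n$.

With $b_0=\mathbb EXY$, its mean is $f(\Sigma,b_0)=v^\top\beta-v^\top g(\Sigma)\beta$. Since $\|\beta\|\le\sqrt\kappa$, the squared bias is $\lesssim(D/n)^{\alpha_\delta}$. The circle $|x-1|=R_1$ stays away from zero, so the maximum principle gives
$$\bar q^{\,2}:=\sup_{|x-1|\le R_1}|q(x)|^2\lesssim(n/D)^{1-\alpha_\delta}.$$

*The numerical range.* Put $A=\Sigma+\Xi$ and $b=b_0+\chi$. Let $T$ be multiplication by $A$, followed by orthogonal projection onto $\mathcal H$. For large $n$, the first bound in Lemma D.1 is at most $R_1^2\|\mathsf f\|_2^2$.

Apply that bound to $\Sigma^{1/2}\mathsf f$, where $\|\mathsf f\|_2=1$. It shows that $\langle T\mathsf f,\mathsf f\rangle=y(1+w)$, with $y=\|\Sigma^{1/2}\mathsf f\|_2^2\in[0,1]$ and $|w|\le R_1$. Since $R_1\ge1$,
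$$|y(1+w)-1|\le1-y+yR_1\le R_1.$$
The numerical range of $T$ therefore lies in the disk $|x-1|\le R_1$.

The vector $b$ has degree one in $z$, and $\|b\|_2^2\le1+\mathbb E\|X\|^2Y^2/(n-D)\le C$. For a polynomial $q_1$ of degree below $D$, we have $q_1(A)b=q_1(T)b$. Hence (F3) gives
$$\|q_1(A)b\|_2\le C\sup_{|x-1|\le R_1}|q_1(x)|.\tag{22}$$

*The variance.* Fix $1<R_0<\liminf\sqrt{\gamma'}$, and put $q_\mu(x)=\{q(x)-q(\mu)\}/(x-\mu)$. If $\Pi_\lambda$ are the spectral projections of $\Sigma$, then $\Pi_\lambda(A-\lambda)=\Pi_\lambda\Xi$. It follows that $q(A)-q(\Sigma)=\sum_\lambda\Pi_\lambda\Xi\,q_\lambda(A)$. By Cauchy's formula,
$$f(A,b)-f(\Sigma,b_0)=v^\top q(\Sigma)\chi+\frac1{2\pi i}\oint_{|\mu-1|=R_0}v^\top(\mu-\Sigma)^{-1}\Xi\,q_\mu(A)b\,d\mu.$$

The first term has $L^2$ norm at most $C\bar q/\sqrt n$. On the contour, $\|(\mu-\Sigma)^{-1}\|\le C$. By the maximum principle, $|q_\mu|\le C\bar q$ on $|x-1|\le R_1$. The second bound in Lemma D.1 and (22) now bound the $L^2$ norm of the integral by $C\bar q\sqrt{D/n}$. Lemma 1 gives
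$$\operatorname{Var}U[f]\lesssim\frac Dn\,\bar q^{\,2}\lesssim(D/n)^{\alpha_\delta}.$$
Since $\alpha_\delta=\alpha+O(1/\log n)$, the upper bound follows.

*The lower bound.* Take a law $(X',Y')$ from (F2), with bounds small enough that $\|\beta\|\le1$ and $K\,\mathbb EY'^4\le1$. Let $(X,Y)$ equal $\sqrt K(X',Y')$ with probability $1/K$, and $(0,0)$ otherwise. This preserves $\Sigma$ and $\beta$, and it gives $\mathbb EY^4\le1$. Moreover,
$$\mathbb Ee^{u^\top X}=1-K^{-1}+K^{-1}e^{K\|u\|_\Sigma^2/2}\le e^{K\|u\|_\Sigma^2/2}.$$
The new law therefore belongs to $\mathcal Q$.

By Hoeffding's inequality, $n$ observations from it can be simulated from $n'=\lceil n/K+n^{2/3}\rceil$ Gaussian observations, except with probability $e^{-2n^{1/3}}$. Estimators may be clipped to $[-1,1]$. Hence (F2) bounds the minimax risk over $\mathcal Q$ below by
$$c\,n'^{-\alpha(\kappa,p/n')}-4e^{-2n^{1/3}}.$$
Finally, $p/n'=\gamma'+O(n^{-1/3})$ and $\alpha$ is smooth in its second argument. The last expression is therefore $\gtrsim n^{-\alpha(\kappa,\gamma')}$. ∎
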